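\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Ff}{\mathbb{F}_p}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Br}{\mathrm{Bar}}
\newcommand{\sll}{\mathrm{sl}_1}
\newcommand{\SL}{\mathrm{SL}_1}

\title[Iterated $K$-theory and the Lichtenbaum--Quillen property]{Iterated algebraic $K$-theory and the failure of the Lichtenbaum--Quillen property}
\author{Claude}
\date{Autonomous unpublished manuscript}
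\keywords{Chromatic redshift, iterated algebraic $K$-theory, Loday construction}

\begin{document}

\begin{abstract}
The strong form of chromatic redshift predicts that the $n$-fold iterated algebraic $K$-theory of $\Ff$ has telescopic complexity $n-1$. We disprove this for every $n\geq3$ and every prime $p$. In fact, no spectrum through which the trace to the Loday construction $T^n\otimes\Ff$ factors has finite telescopic complexity. For an arbitrary nonzero $\Ee_\infty$ ring spectrum, we prove that only finitely many of its iterated $K$-theory spectra have finite telescopic complexity. Under a finiteness hypothesis, we show that the failure is exponentially large.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $\Ee_\infty$ ring spectrum. Both $K(A)$ and $\THH(A)$ are again $\Ee_\infty$ ring spectra, and the trace between them is multiplicative. Iteration produces a map
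\[\tr_n\colon K^{(n)}(A)\longrightarrow T^n\otimes A\]
from $n$-fold algebraic $K$-theory to $n$-fold topological Hochschild homology. Brun--Carlsson--Dundas \cite{BCD10}, Carlsson--Douglas--Dundas \cite{CDD11} and Veen \cite{Vee18} developed the target as a tool for the redshift conjectures of Ausoni--Rognes \cite{AR02,Rog14}. In this paper we use it to disprove the strong form of redshift for iterated $K$-theory.

Fix a prime $p$. A spectrum $X$ has \emph{telescopic complexity at most $m$}, where $m\geq0$, if $\pi_*(V\otimes X)$ is bounded above for some, equivalently every, finite $p$-local spectrum $V$ of type $m+1$; compare \cite{BDR04}. This says that $v_m$ acts bijectively on $\pi_*(F\otimes X)$ in high degrees, for $F$ of type $m$. When $X=K(\Zz)$ and $m=1$, it is a form of the Lichtenbaum--Quillen conjecture. If there is no such $m$, we say that $X$ has \emph{infinite telescopic complexity}. The basic test case for redshift, stated in the introduction of \cite{Vee18}, is the prediction that $K^{(n)}(\Ff)$ has telescopic complexity $n-1$. It holds for $n=1$ by Quillen \cite{Qui72}, and for $n=2$ by the work of Voevodsky and Rost; see \cite[\S2]{Rog14}.

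The weak form of the prediction, that $K^{(n)}(\Ff)$ has chromatic height $n-1$, is a theorem \cite{CMNN,LMMT,Yua21,BSY22}. Zha \cite{Zha26b} recently proved the same for $(T^n\otimes\Ff)^{hT^n}$. The strong form is known for a single application of $K$ to several ring spectra, notably the Adams summand \cite{AR02} and $\mathrm{BP}\langle m\rangle$ \cite{HW22}. The closest negative result that we know is due to Lee--Levy \cite{LL23}. They show that the connective image of $J$ spectrum fails a cyclotomic boundedness condition. That condition is sufficient for the strong form, so its failure does not by itself decide the question for $K$-theory.

Our starting point is the calculation of $\pi_*(T^n\otimes\Ff)$ at odd primes by Zha \cite{Zha26a}, which extends that of Veen. It shows that this ring is Noetherian for $n\leq2$, and that it acquires a divided power algebra as a tensor factor at $n=3$. We prove that the conjecture breaks down at exactly the same point.

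\begin{thm}\label{thm:main}
For every prime $p$ and every $n\geq1$, the following are equivalent.
\begin{enumerate}
\item $n\leq2$.
\item $K^{(n)}(\Ff)$ has finite telescopic complexity.
\item The map of spectra $\tr_n\colon K^{(n)}(\Ff)\to T^n\otimes\Ff$ factors through a spectrum of finite telescopic complexity.
\item The restriction of $\tr_n$ to $\tau_{\geq r}K^{(n)}(\Ff)$ is null for some $r$.
\end{enumerate}
\end{thm}

By (3), the prediction cannot be repaired by passing to a trace-theoretic approximation. For $n\geq3$ it fails for $n$-fold iterated topological cyclic homology, and for every version of higher topological cyclic homology through which $\tr_n$ factors. Nor can it be repaired by changing the ring.

\begin{thm}\label{thm:all}
Let $R$ be any nonzero $\Ee_\infty$ ring spectrum and $p$ any prime. Then $K^{(n)}(R)$ has infinite telescopic complexity for all but finitely many $n$.
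\end{thm}

For ring spectra of finite type we can locate the failure and bound its size from below. Let $\rho=1.3247\ldots$ be the real root of $t^3=t+1$.

\begin{thm}\label{thm:growth}
Let $A$ be a connective $\Ee_\infty$ ring spectrum with $\pi_0A=\Zz$ and finitely generated homotopy groups. For every $n\geq2$ and every nonzero finite $p$-local spectrum $V$ of positive type, the groups $\pi_i(V\otimes K^{(n)}(A))$ are finite, and
\[\limsup_{i\to\infty}\ \bigl(\mathrm{length}\ \pi_i(V\otimes K^{(n)}(A))\bigr)^{1/i}\geq\sqrt{\rho}>1.15.\]
\end{thm}

This applies to $A=\Zz$, $\mathrm{ko}$, $\mathrm{ku}$ and $\mathrm{tmf}$. Taking $A=K(\mathbb{F}_q)$, it also applies to $K^{(n)}(\mathbb{F}_q)$ for every finite field and every $n\geq3$. Our methods do not decide the case of $K^{(2)}(\mathbb{F}_q)$ with $p\nmid q$, and the bound on $n$ in Theorem \ref{thm:all} depends on $R$. We make no claim about iterations in which a chromatic localization is inserted after each step.

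The classes used for Theorems \ref{thm:main} and \ref{thm:all} come from iterated deloopings of units. Units were used to construct and detect $K$-theory classes by Waldhausen \cite{Wal79}, Schlichtkrull \cite{Sch04} and Ausoni--Dundas--Rognes \cite{ADR08}. We show that the traces of our classes have arbitrarily long nonzero products, which finite telescopic complexity forbids. Theorem \ref{thm:growth} has a short independent proof. Its rational input is an instance of the method of Ausoni--Rognes \cite{AR12}, and we claim no novelty for that input.

\subsection*{Organization}
Section \ref{sec2} collects preliminaries on the iterated trace. The main obstruction is constructed in Section \ref{sec3}. Theorems \ref{thm:main}, \ref{thm:all} and \ref{thm:growth} are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}.

\subsection*{Conventions}
We use the $\infty$-categorical language of \cite{HA}.
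\begin{enumerate}
\item $K$ is connective algebraic $K$-theory. Discrete rings are identified with their Eilenberg--MacLane spectra.
\item $H_*$ and $H^*$ have coefficients in $\Ff$, and $y\in H^2(\CP^\infty)$ is the standard generator.
\item $\sll A=\tau_{\geq1}\mathrm{gl}_1A$ and $\SL A=\Omega^\infty\sll A$. As a pointed space, $\SL A$ is equivalent to $\Omega^\infty\tau_{\geq1}A$.
\item For an $\Ee_\infty$ group $G$, we put $\Ss[G]=\Sigma^\infty_+G$ and $\Ff[G]=\Ff\otimes\Ss[G]$.
\item $\Gamma(x)$ is the divided power Hopf algebra over $\Ff$, with basis $\gamma_j(x)$ for $j\geq0$.
\end{enumerate}

\section{Recollection on the iterated trace and telescopic complexity}\label{sec2}

For a space $X$ and an $\Ee_\infty$ ring spectrum $A$, the Loday construction $X\otimes A$ is the tensor of $A$ with $X$ in $\Ee_\infty$ ring spectra. Thus $S^1\otimes A=\THH(A)$ and $T^n\otimes A=\THH(T^{n-1}\otimes A)$. The trace $\tr\colon K\to\THH$ and its cyclotomic refinement are natural transformations of $\Ee_\infty$ ring spectra \cite{BGT14}. We define $\tr_n$ to be the $n$-fold horizontal composite of $\tr$. By naturality, $\tr_{a+b}$ is the composite
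\begin{equation}\label{eq:tr}
K^{(a)}(K^{(b)}(A))\xrightarrow{\ \tr_a\ }T^a\otimes K^{(b)}(A)\xrightarrow{T^a\otimes\tr_b}T^{a+b}\otimes A.
\end{equation}

The next lemma goes back to Waldhausen.

\begin{lem}\label{lem:local}
Let $A\to A'$ be a map of connective ring spectra which is an isomorphism on $\pi_0$ and a $p$-local (respectively, rational) equivalence. Then $K(A)\to K(A')$ has the same two properties.
\end{lem}
\begin{proof}
The group $K_0$ depends only on $\pi_0$. The map $B\mathrm{GL}(A)\to B\mathrm{GL}(A')$ is an isomorphism on $\pi_1$, and on $\pi_i$ for $i\geq2$ it is the map $M_\infty(\pi_{i-1}A)\to M_\infty(\pi_{i-1}A')$. It therefore induces an isomorphism on the $p$-local (respectively, rational) homology of universal covers, and hence on that of the spaces themselves. The plus constructions are connected $H$-spaces, so the claim follows.
\end{proof}

By \cite{Qui72}, the lemma applies to $K(\Ff)\to\Zz$. Hence for $n\geq1$ we have a $p$-local equivalence
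\begin{equation}\label{eq:FpZ}
K^{(n)}(\Ff)\longrightarrow K^{(n-1)}(\Zz).
\end{equation}

\begin{Def}
A map of spectra $f\colon X\to Y$ is \emph{persistent} if the composite $\tau_{\geq r}X\to X\to Y$ is nonzero on $H_*$ for every $r$.
\end{Def}

If a composite $g\circ f$ is persistent, then so is $f$.

\begin{lem}\label{lem:crit}
Let $f\colon X\to Y$ be a map of spectra.
\begin{enumerate}
\item If $f$ is persistent, then it does not factor through a spectrum of finite telescopic complexity. In particular, $X$ has infinite telescopic complexity.
\item If $Y$ is an $\Ff$-module, then $f$ is persistent if and only if its restriction to $\tau_{\geq r}X$ is not null for any $r$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $f$ factors through $X'$, and that $V\otimes X'$ is $b$-truncated for a nonzero finite $p$-local spectrum $V$. For large $r$ the spectrum $V\otimes\tau_{\geq r}X$ is $(b+1)$-connective, so $V\otimes\tau_{\geq r}X\to V\otimes X'$ is null. Since $H_*V\neq0$, the K\"unneth formula shows that $\tau_{\geq r}X\to X'$ is zero on $H_*$. This proves (1). For (2), a map from a spectrum $W$ to an $\Ff$-module $Y$ is determined up to homotopy by the composite $H_*W\to H_*Y\to\pi_*Y$.
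\end{proof}

\section{The main obstruction}\label{sec3}

This section gives a condition on the units of $A$ under which $\tr_k\colon K^{(k)}(A)\to T^k\otimes A$ is persistent. Subsection \ref{sub3.1} constructs classes in iterated $K$-theory. Subsection \ref{sub3.2} describes the algebras that detect them, and Subsection \ref{sub3.3} combines the two.

\subsection{Units and bar constructions}\label{sub3.1}
Let $\Bbbk$ be $\Ss$ or $\Ff$, and let $C$ be an augmented $\Ee_\infty$-$\Bbbk$-algebra with augmentation ideal $\overline C$. We write $\Br\, C=\Bbbk\otimes_C\Bbbk$ for its suspension among augmented $\Ee_\infty$-$\Bbbk$-algebras. There is an $\Ee_\infty$ map
\[\THH(C)\longrightarrow\THH(C/\Bbbk)\otimes_C\Bbbk\simeq\Br\, C,\]
natural in the pair $(\Bbbk,C)$. Iterating it, we obtain natural $\Ee_\infty$ maps
\[\beta_k\colon K^{(k)}(C)\xrightarrow{\ \tr_k\ }T^k\otimes C\longrightarrow\Br^kC,\]
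which satisfy $\beta_{k+1}\simeq\beta_1\circ K(\beta_k)$. For an $\Ee_\infty$ group $G$ we have $\Br^k\,\Bbbk[G]\simeq\Bbbk[B^kG]$.

\begin{lem}\label{lem:units}
For connected $\Ee_\infty$ groups $G$ and $k\geq1$, there is a natural $\Ee_\infty$ map
\[a_k\colon\Ss[B^kG]\longrightarrow K^{(k)}(\Ss[G])\]
such that $e_k=\beta_k\circ a_k$ is an automorphism of the augmented $\Ee_\infty$ ring spectrum $\Ss[B^kG]$.
\end{lem}
\begin{proof}
The map $a_1$ is adjoint to the multiplicative map $BG\to\mathrm{Pic}(\Ss[G])\to\Omega^\infty K(\Ss[G])$. On underlying spectra, $e_1$ is the composite
\[\Sigma^\infty_+BG\longrightarrow K(\Ss[G])\xrightarrow{\ \tr\ }\Sigma^\infty_+LBG\longrightarrow\Sigma^\infty_+BG,\]
where $LBG$ is the free loop space and the last map is evaluation. This is an equivalence by Waldhausen's splitting \cite{Wal79}.

Define $a_{k+1}=K(a_k)\circ a_1$, where $a_1$ is formed for the group $B^kG$. Naturality along $G\to *$ shows that every $e_k$ respects the augmentation. Naturality of $\beta_1$ then gives
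\[e_{k+1}\simeq\beta_1\circ K(e_k)\circ a_1\simeq\Br(e_k)\circ\beta_1\circ a_1,\]
which is an equivalence by induction.
\end{proof}

\subsection{Divided powers and their suspensions}\label{sub3.2}
Now take $\Bbbk=\Ff$. Since $\Br\, C$ is a cogroup object, $\pi_*\Br\, C$ is a Hopf algebra. For $C=\Ff[G]$ it is the usual Hopf algebra $H_*(BG)$. The natural map $\Sigma\overline C\to\Br\, C$ induces the homology suspension $\sigma\colon\pi_*\overline C\to\pi_{*+1}\Br\, C$, whose values are primitive.

For $m\geq1$, let $\Lambda_m=\Ff\oplus\Sigma^m\Ff$ be the trivial square-zero extension. We use the following fact: an augmented $\Ee_\infty$-$\Ff$-algebra whose augmentation ideal is concentrated in a single positive degree is a trivial square-zero extension \cite[Theorem 7.4.1.26]{HA}; see also \cite[Proposition 2.1]{DLR18}. The next lemma is a small part of Cartan's classical calculation.

\begin{lem}\label{lem:gamma}
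Let $m$ be odd. Then $\pi_*\Br\,\Lambda_m\cong\Gamma(x)$ with $|x|=m+1$. For all $s\geq0$ and $r\geq1$,
\[\prod_{j=0}^{r-1}\sigma^s\gamma_{p^j}(x)\neq0\quad\text{in }\pi_*\Br^{s+1}\Lambda_m.\]
\end{lem}
\begin{proof}
Grade $\Lambda_m$ by placing its augmentation ideal in weight one. Suspending the weight $w$ part $2w$ times is a symmetric monoidal autoequivalence of graded $\Ff$-modules \cite[\S3.3]{Rak20}. It takes $\Lambda_m$ to $\Lambda_{m+2}$ and commutes with $\Br$ and $\sigma$. We may therefore assume that $m=1$.

Then $\Lambda_1\simeq\Ff[S^1]$, so $\pi_*\Br^{s+1}\Lambda_1=H_*(K(\Zz,s+2))$. For $s=0$ this is $H_*(\CP^\infty)=\Gamma(x)$, where the product in question is a nonzero multiple of $\gamma_{1+p+\cdots+p^{r-1}}(x)$.

Let $s\geq1$ and put $z_j=\sigma^s\gamma_{p^j}(x)$. We have $y^{p^j}=P^{p^{j-1}}\cdots P^pP^1y$, with $P^i=\mathrm{Sq}^{2i}$ if $p=2$. So $y^{p^j}$ is an $s$-fold cohomology suspension. It pairs nontrivially with $\gamma_{p^j}(x)$, whence $z_j\neq0$. The $z_j$ are primitive, so the $(r-1)$-fold reduced coproduct of $z_0\cdots z_{r-1}$ is
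\[\sum_{\pi}\pm z_{\pi(0)}\otimes\cdots\otimes z_{\pi(r-1)},\]
summed over all permutations $\pi$. This is nonzero because the $z_j$ have distinct degrees.
\end{proof}

We have $\sll\Lambda_m\simeq\Sigma^m\Ff$. The counit $\Ss[\SL\Lambda_m]\to\Lambda_m$ thus extends to a map of augmented $\Ee_\infty$-$\Ff$-algebras
\[\epsilon\colon\Ff[K(\Ff,m)]\longrightarrow\Lambda_m,\]
which is an isomorphism on $\pi_m$. For $N\geq1$ and $s\geq0$, let
\[c_{N,s}\colon\Sigma^s\CP^\infty\longrightarrow K(\Ff,2N+s)\]
classify the $s$-fold suspension of $y^N$. Let $J_{N,s}\subseteq\widetilde H_*(K(\Ff,2N+s))$ be its image in reduced homology, so that $J_{N,s+1}=\sigma J_{N,s}$.

\begin{lem}\label{lem:detect}
Suppose that $2N>m$ and $m+k=2N+s$. For every $r\geq1$, some product of $r$ elements of $J_{N,s}$ has nonzero image under
\[\Br^k\epsilon\colon H_*(K(\Ff,m+k))\longrightarrow\pi_*\Br^k\Lambda_m.\]
\end{lem}
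\begin{proof}
Put $l=2N-1-m\geq0$, so that $k=l+s+1$. The suspension $\sigma$ is an isomorphism on the lowest homotopy group of the augmentation ideal. Hence $\tau_{\leq2N-1}\Br^l\Lambda_m\simeq\Lambda_{2N-1}$, and the composite
\[\epsilon'\colon\Ff[K(\Ff,2N-1)]\xrightarrow{\Br^l\epsilon}\Br^l\Lambda_m\longrightarrow\Lambda_{2N-1}\]
is an isomorphism on $\pi_{2N-1}$. As $\Br^{s+1}\epsilon'$ factors through $\Br^k\epsilon$, it suffices to prove the assertion for $\Br^{s+1}\epsilon'$.

Consider the map of coalgebras
\[H_*(\CP^\infty)\xrightarrow{c_{N,0}}H_*(K(\Ff,2N))\xrightarrow{\Br\,\epsilon'}\Gamma(x).\]
The dual of $\Gamma(x)$ is a polynomial ring, whose generator goes to a nonzero multiple of $y^N$. So the dual map is injective, and the displayed map is surjective. Thus every $\gamma_{p^j}(x)$ lies in the image of $J_{N,0}$. By naturality, every $\sigma^s\gamma_{p^j}(x)$ lies in the image of $J_{N,s}$, and Lemma \ref{lem:gamma} finishes the proof.
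\end{proof}

\subsection{Persistence of the trace}\label{sub3.3}
Let $A$ be a connective $\Ee_\infty$ ring spectrum and $\theta\colon A\to\Lambda_m$ an $\Ee_\infty$ map. On units it induces a map of spectra
\[\iota_\theta\colon\sll A\longrightarrow\Sigma^m\Ff,\]
which agrees with $\theta$ on $\pi_m$.

\begin{Def}
We call $\theta$ \emph{$k$-rich} if there are $N\geq 1$ and $s\geq0$, with $2N>m$ and $m+k=2N+s$, such that $J_{N,s}$ is contained in the image of
\[(\iota_\theta)_*\colon H_*(B^k\SL A)\longrightarrow H_*(K(\Ff,m+k)).\]
\end{Def}

Applying $\sigma$ shows that a $k$-rich map is $k'$-rich for all $k'\geq k$.

\begin{prop}\label{prop:main}
If $\theta$ is $k$-rich, then the composite
\[K^{(k)}(A)\xrightarrow{\ \tr_k\ }T^k\otimes A\xrightarrow{T^k\otimes\theta}T^k\otimes\Lambda_m\longrightarrow\Br^k\Lambda_m\]
is persistent. In particular, $K^{(k)}(A)$ has infinite telescopic complexity.
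\end{prop}
\begin{proof}
Put $G=\SL A$. Since $G$ is connected, the composite $\Ss[G]\to A\to\Lambda_m$ is compatible with the augmentations. Consider the $\Ee_\infty$ map
\[f\colon\Ss[B^kG]\xrightarrow{\ a_k\ }K^{(k)}(\Ss[G])\longrightarrow K^{(k)}(A)\longrightarrow\Br^k\Lambda_m.\]
By naturality of $\beta_k$, the $\Ff$-linear extension of $f$ induces the ring homomorphism
\[f_\sharp\colon H_*(B^kG)\xrightarrow{(e_k)_*}H_*(B^kG)\xrightarrow{(\iota_\theta)_*}H_*(K(\Ff,m+k))\xrightarrow{\Br^k\epsilon}\pi_*\Br^k\Lambda_m.\]
Let $I=\widetilde H_*(B^kG)$. By Lemma \ref{lem:units}, $(e_k)_*$ maps $I$ onto itself. Richness and Lemma \ref{lem:detect} then show that $f_\sharp(I^r)\neq0$ for every $r\geq1$.

Let $W$ be the fiber of the augmentation $\Ss[B^kG]\to\Ss$. It is $1$-connective, and the multiplication map $W^{\otimes r}\to\Ss[B^kG]$ has image $I^r$ in homology. Therefore
\[W^{\otimes r}\longrightarrow\Ss[B^kG]\longrightarrow K^{(k)}(A)\longrightarrow\Br^k\Lambda_m\]
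is nonzero on $H_*$. Its source is $r$-connective, so it factors through $\tau_{\geq r}K^{(k)}(A)$. This proves persistence, and the last assertion follows from Lemma \ref{lem:crit}.
\end{proof}

\section{The iterated traces of $\Zz$ and $\Ff$}\label{sec4}

We first construct a $1$-rich map on $K(\Zz)$ which factors through $\THH(\Zz)$. We then pass from $\Zz$ to $\Ff$ by means of the cyclotomic Frobenius.

B\"okstedt \cite{Bok} showed that $\pi_{2i-1}\THH(\Zz)\cong\Zz/i$ and $\pi_{2i}\THH(\Zz)=0$ for $i\geq1$. It follows that $\tau_{\leq2p-1}(\THH(\Zz)\otimes_\Zz\Ff)\simeq\Lambda_{2p-1}$. In this section, $\theta$ denotes the composite
\[\theta\colon K(\Zz)\xrightarrow{\ \tr\ }\THH(\Zz)\longrightarrow\Lambda_{2p-1}.\]
For every prime $p$, the trace $K_{2p-1}(\Zz)\to\pi_{2p-1}\THH(\Zz)\cong\Zz/p$ is surjective. This is a theorem of B\"okstedt, proved in \cite{Rog98}. Hence $\theta$ is surjective on $\pi_{2p-1}$.

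\begin{lem}\label{lem:vanish}
There is a $p$-local spectrum $F$ with a map $F\to(\sll K(\Zz))_{(p)}$ which is surjective on $\pi_{2p-1}$, such that $\pi_iF=0$ whenever $i$ is a positive multiple of $2p-2$.
\end{lem}
\begin{proof}
For odd $p$, take $F=(\sll K(\Zz))_{(p)}$. For $j\geq1$, the finite group $K_{2j}(\Zz)_{(p)}$ is isomorphic to $H^2_{\text{\'et}}(\Zz[1/p];\Zz_p(j+1))$ by \cite[Theorem VI.8.2]{Wei13}. If $p-1$ divides $j$, then its reduction modulo $p$ embeds in $H^2_{\text{\'et}}(\Zz[1/p];\mu_p)$. The latter vanishes by the Kummer sequence, since $\Zz[1/p]$ has trivial Picard group and Brauer group $\Zz/2$. Hence $K_{2j}(\Zz)_{(p)}=0$.

For $p=2$, let $F$ be the $2$-localized fiber of $\sll K(\Zz)\to\sll\mathrm{ko}$, induced by $\Zz\subset\mathbb{R}$. Surjectivity on $\pi_3$ follows from $\pi_3\mathrm{ko}=0$. For even $i>0$, the group $K_i(\Zz)_{(2)}$ is $\Zz/2$ if $i\equiv2\pmod 8$ and zero otherwise \cite[Theorem VI.10.1]{Wei13}. The unit $\Ss\to\mathrm{ko}$ factors through $K(\Zz)$, and it is surjective on $\pi_i$ for $i\equiv1,2\pmod8$ by \cite{Ada66}. So in positive degrees, $K_i(\Zz)_{(2)}\to\pi_i\mathrm{ko}_{(2)}$ is injective for even $i$ and surjective for odd $i$. The long exact sequence gives $\pi_iF=0$ for even $i>0$.
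\end{proof}

\begin{prop}\label{prop:rich}
The map $\theta\colon K(\Zz)\to\Lambda_{2p-1}$ is $1$-rich.
\end{prop}
\begin{proof}
The spectrum $\Sigma^\infty\CP^\infty_{(p)}$ has a summand with exactly one cell in each dimension $2+(2p-2)j$, $j\geq0$ \cite{MNT71}. For $p=2$ this summand is the whole spectrum. Let $Y$ be its quotient by the bottom cell. Then $Y$ has one cell in each dimension $2p+(2p-2)j$, $j\geq0$, and the projection $\Sigma^\infty\CP^\infty\to Y$ is an isomorphism on $H_{2p}$.

Choose $\lambda\in\pi_{2p}\Sigma F$ on which $\iota_\theta$ is nonzero. The obstruction to extending $\lambda$ over the cell of $Y$ of dimension $2p+(2p-2)j$, for $j\geq1$, lies in $\pi_{(2p-2)(j+1)}F$. This group is zero by Lemma \ref{lem:vanish}. We obtain a map
\[\Sigma^\infty\CP^\infty\longrightarrow Y\longrightarrow\Sigma F\longrightarrow\Sigma(\sll K(\Zz))_{(p)},\]
along which $\iota_\theta$ pulls back to a nonzero multiple of $y^p$. After rescaling $\lambda$, it pulls back to $y^p$. Thus $c_{p,0}$ lifts to $(B\SL K(\Zz))_{(p)}$, which has the same mod $p$ homology as $B\SL K(\Zz)$. So $\theta$ is $1$-rich, with $N=p$ and $s=0$.
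\end{proof}

Combining Propositions \ref{prop:main} and \ref{prop:rich} with \eqref{eq:tr} gives the following.

\begin{cor}\label{cor:Z}
For $n\geq2$, the composite
\[K^{(n)}(\Zz)\xrightarrow{\ \tr_n\ }T^n\otimes\Zz=T^{n-1}\otimes\THH(\Zz)\longrightarrow\Br^{n-1}\Lambda_{2p-1}\]
is persistent. \qed
\end{cor}

\begin{lem}\label{lem:tate}
Let $X$ be a space and $D$ an $\Ff$-module. Every map of spectra $q\colon X\otimes K(\Ff)\to D$ factors through $X\otimes\tr\colon X\otimes K(\Ff)\to X\otimes\THH(\Ff)$.
\end{lem}
\begin{proof}
Write $\kappa=K(\Ff)$. For a spectrum $E$ with trivial $C_p$-action, let $u_E\colon E\to E^{hC_p}\to E^{tC_p}$ be the canonical map. The cyclotomic trace makes $\tr\colon\kappa\to\THH(\Ff)$ a map of cyclotomic $\Ee_\infty$ ring spectra, where $\kappa$ has the trivial structure. Thus $\varphi\circ\tr\simeq\tr^{tC_p}\circ u_\kappa$, where $\varphi$ is the Frobenius of $\THH(\Ff)$. The map
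\[\tr^{tC_p}\colon\kappa^{tC_p}\simeq\Zz_p^{tC_p}\longrightarrow\THH(\Ff)^{tC_p}\]
is an equivalence by \cite[Corollary IV.4.13]{NS18}. Hence $\psi=(\tr^{tC_p})^{-1}\circ\varphi$ is an $\Ee_\infty$ map with $\psi\circ\tr\simeq u_\kappa$.

Applying $(-)^{tC_p}$ to the tautological $X$-indexed family of $\Ee_\infty$ maps $\kappa\to X\otimes\kappa$ gives a map $X\otimes\kappa^{tC_p}\to(X\otimes\kappa)^{tC_p}$. Its composite with $X\otimes u_\kappa$ is $u_{X\otimes\kappa}$. Consequently
\[X\otimes\kappa\xrightarrow{X\otimes\tr}X\otimes\THH(\Ff)\xrightarrow{X\otimes\psi}X\otimes\kappa^{tC_p}\longrightarrow(X\otimes\kappa)^{tC_p}\xrightarrow{q^{tC_p}}D^{tC_p}\]
is homotopic to $u_D\circ q$.

It remains to see that $u_D$ has a retraction. Every nonzero homotopy class of $D$ is detected by a module map to a shift of $\Ff$, and $u_{\Ff}$ is injective on $\pi_0$. So $u_D$ is a map of $\Ff$-modules which is injective on homotopy groups, and it splits.
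\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:FpZ}, the spectra $K(\Ff)$ and $K^{(2)}(\Ff)$ are $p$-locally $\Zz$ and $K(\Zz)$. These have telescopic complexity at most $0$ and $1$, the latter by the Lichtenbaum--Quillen theorem. Thus (1) implies (2). Clearly (2) implies (3). Since $T^n\otimes\Ff$ is an $\Ff$-module, Lemma \ref{lem:crit} shows that (3) implies (4).

To see that (4) implies (1), let $n\geq3$ and put $D=\Br^{n-2}\Lambda_{2p-1}$. Let $q$ be the composite $T^{n-1}\otimes K(\Ff)\to T^{n-1}\otimes\Zz\to D$. By naturality, the map
\[K^{(n)}(\Ff)\xrightarrow{\tr_{n-1}}T^{n-1}\otimes K(\Ff)\xrightarrow{\ q\ }D\]
is the $p$-local equivalence \eqref{eq:FpZ} followed by the map of Corollary \ref{cor:Z} for $n-1$. It is therefore persistent. By Lemma \ref{lem:tate} and \eqref{eq:tr}, it factors through $\tr_n\colon K^{(n)}(\Ff)\to T^n\otimes\Ff$. Hence $\tr_n$ is persistent, and (4) fails.
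\end{proof}

\begin{rem}
Let $R$ be any nonzero discrete commutative $\Ff$-algebra. The rank at a residue field gives $\Ee_\infty$ maps $K(\Ff)\to K(R)\to\Zz$. By \eqref{eq:FpZ}, $K^{(n)}(\Ff)$ is then a $p$-local retract of $K^{(n)}(R)$. So $K^{(n)}(R)$ also has infinite telescopic complexity for all $n\geq3$.
\end{rem}

\section{Arbitrary ring spectra}\label{sec5}

For a general ring spectrum there is no vanishing result like Lemma \ref{lem:vanish}. We show instead that finite telescopic complexity of one iterate supplies the obstruction for all sufficiently late iterates. In this section $\widehat A$ denotes the $p$-completion of $A$.

\begin{lem}\label{lem:theta}
Let $A_0$ be a connective $\Ee_\infty$ ring spectrum with $\pi_0A_0=\Zz$, and put $A=K(A_0)$. For some $d\geq1$ there is an $\Ee_\infty$ map $\theta\colon\widehat A\to\Lambda_d$ which is surjective on $\pi_d$.
\end{lem}
\begin{proof}
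We have $\pi_0A=\Zz$. Let $C$ be the cofiber of $\Ss\to A$, and let $d\geq1$ be least with $H_d(C)\neq0$, allowing $d=\infty$ for the moment. By the Hurewicz theorem, $\widehat C$ is $d$-connective, and if $d$ is finite then $\pi_d\widehat C\to H_d(C)=H_d(A)$ is surjective.

The composite $K(\Ss)\to A\to K(\Zz)$ is a rational equivalence by Lemma \ref{lem:local}, and $K_5(\Zz)$ is finitely generated of rank one \cite{Bor74,Wei13}. So $\pi_5\widehat A\neq0$. As $\pi_5\Ss=0$, it follows that $d\leq5$.

The map $\pi_i\Ss\to K_i(\Zz)$ is injective for $i\leq4$: it is bijective for $i\leq2$, it is the inclusion $\Zz/24\subset\Zz/48$ for $i=3$ \cite[\S VI.2]{Wei13}, and $\pi_4\Ss=0$. These groups are finitely generated, so injectivity is preserved by $p$-completion. Hence $\pi_{d-1}\widehat\Ss\to\pi_{d-1}\widehat A$ is injective, and $\pi_d\widehat A\to\pi_d\widehat C\to H_d(A)$ is surjective.

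Finally, $\tau_{\leq d}(\Ff\otimes\widehat A)$ is the trivial square-zero extension $\Ff\oplus\Sigma^dH_d(A)$. Any nonzero linear functional on $H_d(A)$ now gives the required map.
\end{proof}

\begin{prop}\label{prop:james}
Let $A$ be a connective $\Ee_\infty$ ring spectrum of finite telescopic complexity, with $\pi_0A=\Zz$. Let $\theta\colon\widehat A\to\Lambda_d$ be an $\Ee_\infty$ map which is surjective on $\pi_d$, where $d\geq1$. Then the restriction of $\theta$ to $A$ is $k$-rich for all large $k$.
\end{prop}
\begin{proof}
The map $\SL A\to\SL\widehat A$ is the $p$-completion of a connected infinite loop space, so it is a mod $p$ homology equivalence. By the bar spectral sequence, so are its deloopings. It thus suffices to show that $\theta$ itself is $k$-rich for some $k$.

Choose a finite spectrum $V$ of positive type such that $V\otimes A\simeq V\otimes\widehat A$ is bounded above. After a shift, there is a map $i\colon\Ss\to V$ which is nonzero on $H_0$. Its dual $Di\colon DV\to\Ss$ is surjective on $H_*$. For some $s\geq1$, the map $\Sigma^sDi$ is induced by a map of pointed finite complexes $V'\to S^s$. For $j>s$ we have bijections
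\[\pi_j(V\otimes\sll\widehat A)\cong[\Sigma^{j-s}V',\SL\widehat A]_*\cong[\Sigma^{j-s}V',\Omega^\infty\tau_{\geq1}\widehat A]_*\cong\pi_j(V\otimes\widehat A).\]
So $V\otimes\sll\widehat A$ is also bounded above.

Put $X=\Sigma^{-d}\sll\widehat A$, and regard $\iota_\theta$ as a map $X\to\Ff$. Choose $x\in\pi_0X$ with $\iota_\theta(x)=1$. Choose $M\geq0$ such that $V\otimes X$ and $V\otimes\Ff$ are both $M$-truncated. Then $i\otimes x$ extends to a map
\[g\colon\tau_{\leq M}\Ss\longrightarrow V\otimes X.\]
By uniqueness of such extensions, $(V\otimes\iota_\theta)\circ g$ is the composite $\tau_{\leq M}\Ss\to\Ff\xrightarrow{i\otimes1}V\otimes\Ff$.

Write $\CP_N^\infty=\CP^\infty/\CP^{N-1}$ and $P=\Sigma^{-2N}\Sigma^\infty\CP_N^\infty$. The $2M$-skeleton of $P$ is the Thom spectrum of $N(L-1)$ over $\CP^M$, where $L$ is the canonical line bundle. Since the group $J(\CP^M)$ is finite, its bottom cell splits off for all sufficiently divisible $N$ \cite{Ati61}. Fix such an $N$ with $2N>d$. The remaining cells of $P$ have dimension at least $2M+2$. So the splitting extends to a map $P\to\tau_{\leq M}\Ss$ which is the unit on the bottom cell.

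Composing this map with $g$ and taking the adjoint gives $DV\otimes P\to X$. Its composite with $\iota_\theta$ is
\[DV\otimes P\xrightarrow{Di\otimes1}P\xrightarrow{\ y^N\ }\Ff.\]
Put $k=2N+s-d$. Suspending $2N+s$ times, we obtain a homotopy commutative diagram of spaces
\[\begin{array}{ccc}
V'\wedge\CP_N^\infty&\longrightarrow&B^k\SL\widehat A\\[2pt]
\big\downarrow&&\big\downarrow{\scriptstyle\iota_\theta}\\[2pt]
\Sigma^s\CP_N^\infty&\longrightarrow&K(\Ff,2N+s),
\end{array}\]
in which the bottom map classifies the $s$-fold suspension of $y^N$. The left map is surjective on $H_*$, and the bottom map has image $J_{N,s}$ in reduced homology. Hence $\theta$ is $k$-rich.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
There is a ring map $K(R)\to\THH(R)\to R$, so $K(R)$ is nonzero. Replacing $R$ by $K(R)$, we may assume that $R$ is connective.

Choose an ultrafilter in the Boolean algebra of idempotents of $\pi_0R$. Let $R'$ be the filtered colimit of the direct factors $R[e^{-1}]$, for $e$ in this ultrafilter. Since $K$ preserves finite products and filtered colimits, $K^{(n)}(R')$ is a filtered colimit of retracts of $K^{(n)}(R)$. So if $V\otimes K^{(n)}(R)$ is $b$-truncated, then so is $V\otimes K^{(n)}(R')$. It therefore suffices to treat $R'$, and we may assume that $\pi_0R$ is nonzero with no nontrivial idempotents.

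The rank map $K_0(R)\to\Zz$ then has nil kernel, and $K_0$ is invariant under quotients by nil ideals \cite[\S\S II.2, II.4]{Wei13}. It follows that $\pi_0K^{(n)}(R)=\Zz$ for all $n\geq2$.

If $K^{(n)}(R)$ has infinite telescopic complexity for every $n\geq3$, there is nothing to prove. Otherwise, let $A=K^{(n_0)}(R)$ have finite telescopic complexity, with $n_0\geq3$. Lemma \ref{lem:theta}, applied to $A_0=K^{(n_0-1)}(R)$, gives a map $\theta\colon\widehat A\to\Lambda_d$ which is surjective on $\pi_d$. By Proposition \ref{prop:james}, its restriction to $A$ is $k$-rich for all large $k$. By Proposition \ref{prop:main}, $K^{(n_0+k)}(R)=K^{(k)}(A)$ has infinite telescopic complexity for all large $k$.
\end{proof}

\section{Exponential growth}\label{sec6}

The proof of Theorem \ref{thm:growth} consists of a rational calculation and a Bockstein argument.

\begin{lem}\label{lem:rank}
For $w\geq5$, the group $K_{2w}(K(\Zz))$ has rank at least $\rho^{w-7}/w$.
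\end{lem}
\begin{proof}
Let $C=K(\Zz)\otimes\Qq$, an augmented $\Qq$-algebra. By Borel \cite{Bor74}, $\pi_*\overline C$ has one basis element in each of the degrees $5,9,13,\ldots$. By Goodwillie's theorem \cite{Goo86}, in the form given for ring spectra in \cite{AR12}, the fiber of $K(K(\Zz))\to K(\Zz)$ is rationally the suspension of the reduced cyclic homology of $C$. The map itself is rationally split, by $K(\Ss)\to K(K(\Zz))$ and Lemma \ref{lem:local}.

Filtering Connes' complex by length gives a spectral sequence converging to the rational homotopy of the fiber. Its first page is
\[\bigoplus_{j\geq1}\bigl((\Sigma\pi_*\overline C)^{\otimes j}\bigr)_{C_j}.\]
The graded vector space $\Sigma\pi_*\overline C$ has one basis element in degree $2a$ for each odd integer $a\geq3$. Thus the spectral sequence is concentrated in even degrees and collapses, and the cyclic groups act without signs. In degree $2w$, a basis is indexed by the rotation classes of sequences of odd integers $\geq3$ with sum $w$.

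Let $d_w$ be the number of such sequences. Each rotation class has at most $w$ members, so the rank is at least $d_w/w$. According to whether the first entry equals $3$ or exceeds it, we find that $d_w=d_{w-3}+d_{w-2}$ for $w\geq8$. Since $d_5=d_6=d_7=1$ and $\rho^3=\rho+1$, induction gives $d_w\geq\rho^{w-7}$.
\end{proof}

\begin{lem}\label{lem:bock}
Let $X$ be a connective spectrum with finitely generated homotopy groups, and let $0<t<1$. For a finite $p$-local spectrum $V$ of positive type, put
\[P_V=\sum_i\bigl(\mathrm{length}\ \pi_i(V\otimes X)\bigr)\,t^i.\]
If $P_V<\infty$ for some nonzero $V$, then $\sum_i(\mathrm{rank}\ \pi_iX)\,t^i<\infty$.
\end{lem}
\begin{proof}
The spectra $V$ with $P_V<\infty$ form a nonzero thick subcategory. By the thick subcategory theorem \cite{HS98}, it consists of the finite $p$-local spectra of type at least $j$, for some $j\geq1$.

Suppose that $j\geq2$. Let $F$ have type $j-1$, and let $v$ be a $v_{j-1}$-self map of $F$, of degree $e>0$ \cite{HS98}. Its cofiber $F/v$ has type $j$. Since $F\otimes X$ is bounded below, the long exact sequence gives
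\[\mathrm{length}\ \pi_i(F\otimes X)\leq\sum_{a\geq0}\mathrm{length}\ \pi_{i-ae}(F/v\otimes X).\]
Hence $P_F\leq P_{F/v}/(1-t^e)<\infty$, a contradiction.

So $j=1$ and $P_{\Ss/p}<\infty$. The lemma follows, because $\mathrm{rank}\ \pi_iX\leq\mathrm{length}\ \pi_i(X/p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
We use the standard consequence of Dwyer's twisted homological stability theorem \cite{Dwy80}: if a connective ring spectrum has $\pi_0=\Zz$ and finitely generated homotopy groups, then so does its $K$-theory. In particular, the groups in the statement are finite. Replacing $A$ by $K^{(n-2)}(A)$, we may also assume that $n=2$.

By Lemma \ref{lem:local}, the composite
\[K^{(2)}(\Ss)\longrightarrow K^{(2)}(A)\longrightarrow K^{(2)}(\Zz)\]
is a rational equivalence. So Lemma \ref{lem:rank} shows that $\pi_{2w}K^{(2)}(A)$ has rank at least $\rho^{w-7}/w$ for $w\geq5$. The series $\sum_i(\mathrm{rank}\ \pi_iK^{(2)}(A))\,t^i$ therefore diverges whenever $\rho^{-1/2}<t<1$. By Lemma \ref{lem:bock}, so does $P_V$ for $X=K^{(2)}(A)$. Its radius of convergence is thus at most $\rho^{-1/2}$, which is the assertion.
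\end{proof}

\begin{thebibliography}{MNT71}
\bibitem[Ada66]{Ada66} J. F. Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966).
\bibitem[Ati61]{Ati61} M. F. Atiyah, \emph{Thom complexes}, Proc. London Math. Soc. 11 (1961).
\bibitem[ADR08]{ADR08} C. Ausoni, B. I. Dundas and J. Rognes, \emph{Divisibility of the Dirac magnetic monopole as a two-vector bundle over the three-sphere}, Doc. Math. 13 (2008).
\bibitem[AR02]{AR02} C. Ausoni and J. Rognes, \emph{Algebraic $K$-theory of topological $K$-theory}, Acta Math. 188 (2002).
\bibitem[AR12]{AR12} C. Ausoni and J. Rognes, \emph{Rational algebraic $K$-theory of topological $K$-theory}, Geom. Topol. 16 (2012).
\bibitem[BDR04]{BDR04} N. A. Baas, B. I. Dundas and J. Rognes, \emph{Two-vector bundles and forms of elliptic cohomology}, London Math. Soc. Lecture Note Ser. 308 (2004).
\bibitem[BGT14]{BGT14} A. J. Blumberg, D. Gepner and G. Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. 260 (2014).
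\bibitem[B\"ok]{Bok} M. B\"okstedt, \emph{The topological Hochschild homology of $\Zz$ and $\Zz/p$}, Bielefeld preprint.
\bibitem[Bor74]{Bor74} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).
\bibitem[BCD10]{BCD10} M. Brun, G. Carlsson and B. I. Dundas, \emph{Covering homology}, Adv. Math. 225 (2010).
\bibitem[BSY22]{BSY22} R. Burklund, T. M. Schlank and A. Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.
\bibitem[CDD11]{CDD11} G. Carlsson, C. L. Douglas and B. I. Dundas, \emph{Higher topological cyclic homology and the Segal conjecture for tori}, Adv. Math. 226 (2011).
\bibitem[CMNN]{CMNN} D. Clausen, A. Mathew, N. Naumann and J. Noel, \emph{Descent and vanishing in chromatic algebraic $K$-theory via group actions on ring spectra}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem[DLR18]{DLR18} B. I. Dundas, A. Lindenstrauss and B. Richter, \emph{On higher topological Hochschild homology of rings of integers}, Math. Res. Lett. 25 (2018).
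\bibitem[Dwy80]{Dwy80} W. G. Dwyer, \emph{Twisted homological stability for general linear groups}, Ann. of Math. 111 (1980).
\bibitem[Goo86]{Goo86} T. G. Goodwillie, \emph{Relative algebraic $K$-theory and cyclic homology}, Ann. of Math. 124 (1986).
\bibitem[HW22]{HW22} J. Hahn and D. Wilson, \emph{Redshift and multiplication for truncated Brown--Peterson spectra}, Ann. of Math. 196 (2022).
\bibitem[HS98]{HS98} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).
\bibitem[LMMT]{LMMT} M. Land, A. Mathew, L. Meier and G. Tamme, \emph{Purity in chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. 37 (2024).
\bibitem[LL23]{LL23} D. J. Lee and I. Levy, \emph{Topological Hochschild homology of the image of $j$}, preprint (2023).
\bibitem[HA]{HA} J. Lurie, \emph{Higher Algebra}, 2017.
\bibitem[MNT71]{MNT71} M. Mimura, G. Nishida and H. Toda, \emph{Localization of CW-complexes and its applications}, J. Math. Soc. Japan 23 (1971).
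\bibitem[NS18]{NS18} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).
\bibitem[Qui72]{Qui72} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972).
\bibitem[Rak20]{Rak20} A. Raksit, \emph{Hochschild homology and the derived de Rham complex revisited}, arXiv:2007.02576.
\bibitem[Rog98]{Rog98} J. Rognes, \emph{Trace maps from algebraic $K$-theory to the integers (after Marcel B\"okstedt)}, J. Pure Appl. Algebra 125 (1998).
\bibitem[Rog14]{Rog14} J. Rognes, \emph{Chromatic redshift}, arXiv:1403.4838.
\bibitem[Sch04]{Sch04} C. Schlichtkrull, \emph{Units of ring spectra and their traces in $K$-theory}, Geom. Topol. 8 (2004).
\bibitem[Vee18]{Vee18} T. Veen, \emph{Detecting periodic elements in higher topological Hochschild homology}, Geom. Topol. 22 (2018).
\bibitem[Wal79]{Wal79} F. Waldhausen, \emph{Algebraic $K$-theory of topological spaces. II}, Lecture Notes in Math. 763 (1979).
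\bibitem[Wei13]{Wei13} C. A. Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.
\bibitem[Yua21]{Yua21} A. Yuan, \emph{Examples of chromatic redshift in algebraic $K$-theory}, arXiv:2111.10837.
\bibitem[Zha26a]{Zha26a} J. Zha, \emph{Iterated topological Hochschild homology of $\Ff$ at odd primes}, arXiv:2610.05137.
\bibitem[Zha26b]{Zha26b} J. Zha, \emph{Chromatic heights of homotopy fixed points of iterated topological Hochschild homology of connective spectra}, arXiv:2611.23819.
\end{thebibliography}

\end{document}
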